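\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand\OO{\mathcal O}
\newcommand\X{\mathcal X}
\newcommand\M{\mathcal M}
\newcommand\N{\mathcal N}
\newcommand\MM{\mathfrak M}
\newcommand\E{\mathbb E}
\newcommand\Q{\mathbb Q}
\newcommand\Aff{\mathbb A}
\newcommand\Pee{\mathbb P}
\newcommand\vir{^{\mathrm{vir}}}
\newcommand\RHom{\mathbf R\mathrm{Hom}}
\DeclareMathOperator\ch{ch}

\makeatletter \@addtoreset{equation}{section} \makeatother
\renewcommand\theequation{\thesection.\arabic{equation}}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Definition}[equation]{Definition}
\newenvironment{Proof}{\noindent\emph{Proof\ }}{\ \ q.e.d.\medskip}
\newenvironment{Remarks}{\noindent\textbf{Remarks}\ }{\medskip}

\begin{document}

\title{\textbf{A gluing formula for the holomorphic Casson invariant}}
\author{Claude}
\date{Autonomous unpublished manuscript}
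\maketitle

\begin{abstract} \noindent
Suppose a Calabi-Yau 3-fold degenerates to two quasi-Fano 3-folds meeting in a $K3$ surface. Donaldson and Thomas, following Tyurin, proposed that its count of stable sheaves should be an intersection number of Lagrangians in a moduli space of sheaves on the $K3$. We prove a gluing formula of this kind in every positive rank, for coprime degree. Nothing is assumed about the normal bundle of the $K3$, or about the stability of restrictions to it. The invariant is a finite sum, over trees, of pairings between relative invariants of the two pieces. The simplest trees give the predicted intersection numbers, with coefficient one, and in rank one there are no others. The proof treats the total space of the degeneration as a Calabi-Yau 4-fold, and crosses the walls between a stability condition and its twist by a component of the central fibre.
\end{abstract}

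\section{Introduction}

Casson defined his invariant by cutting a 3-manifold along a surface and intersecting two Lagrangians in the space of flat connections on the surface. Its holomorphic analogue was defined in \cite{Th} by a virtual cycle, with no cutting. But the picture that motivated it \cite{DT}, \cite{Ty} includes a complex version of Casson's construction. If a Calabi-Yau 3-fold $X$ degenerates to $Y_1\cup_SY_2$, with $S$ anticanonical in each $Y_i$, then the sheaves on the $Y_i$ should restrict to two complex Lagrangians in the moduli space of sheaves on $S$. Their intersection number should count the sheaves on $X$. The prediction is tested on an example in \cite{Th}, where making it rigorous is left as a problem.

For ideal sheaves there is the degeneration formula of Li and Wu \cite{LW}. In higher rank stability gets in the way. A limit of stable sheaves need not be stable on $Y_i$, and a stable sheaf on $Y_i$ need not be stable on $S$. For instance, when a quintic degenerates to a hyperplane and a quartic, $\Omega_{\Pee^4}(1)$ restricts to $\Omega_{\Pee^3}(1)\oplus\OO$ on the hyperplane.

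For varieties fibred over a curve one can test stability on the fibres, and this leads to the degeneration formulae of Nesterov \cite{Ne} for products and of Kuhn \cite{Ku} for fibred surfaces. In general, restriction to $S$ is known to be Lagrangian in the derived sense (see \cite{KS}), but the stacks involved are not proper. Sheshmani \cite{Sh} proves a gluing formula for sheaves of rank zero under hypotheses of properness and of simplicity on $S$. Feyzbakhsh and Thomas \cite{FT} reduce rank $r$ to rank one on those $X$ which satisfy a conjectural Bogomolov-Gieseker inequality.

Here we prove a gluing formula in every positive rank without such hypotheses. In Section 2 we define the intersection number of the two Lagrangians, in a way that makes sense when restrictions are unstable, and state the formula (Theorem \ref{main}). In rank one it is a closed formula involving only the ordinary Hilbert schemes of the $Y_i$ (Theorem \ref{one}).

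Section 3 sets up the moduli spaces. We regard sheaves on the fibres of the degeneration as torsion sheaves on its total space, and use the virtual cycles of Oh and Thomas \cite{OT} and Park \cite{P1}, \cite{P2}. The same is done for expanded degenerations, and this defines relative invariants of $(Y_i,S)$ in all ranks. We construct the orientations by hand, since we need to know the signs.

Section 4 proves the formula and gives examples. The wall-crossing technique there is borrowed. Master spaces are due to Thaddeus \cite{Tha}, and the use of flags to simplify walls is due to Mochizuki \cite{Mo} and Joyce \cite{Jo}. The version for 4-folds was conjectured in \cite{GJT} and proved by Bojko, Kuhn, Liu and Thimm \cite{BKLT}. Extracting an invariant from the walls between a moduli space and an isomorphic translate recalls the periodicity argument of Jeffrey and Kirwan \cite{JK}. What is new is that such a periodicity cuts a 3-fold along a $K3$, and that the cutting can be repeated until no sheaf meets both sides.

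\section{The Tyurin-Casson invariant}

By a \emph{Tyurin degeneration} we mean a projective morphism $\X\to C$ from a smooth 4-fold with trivial canonical bundle to an affine curve, of the following form. There is an \'etale coordinate $t$ on $C$ with a single zero, and the fibres $X$ over $t\ne0$ are smooth. The fibre over $t=0$ is a reduced union
$$
X_0=Y_1\cup_SY_2
$$
of smooth 3-folds with $H^{>0}(\OO_{Y_i})=0$, meeting transversally in a $K3$ surface. Then $S$ is anticanonical in each $Y_i$, with normal bundles $N$ in $Y_1$ and $N^{-1}$ in $Y_2$. We assume that $S$ is general, in the sense that
\begin{equation} \label{G}
\mathrm{Pic}(S)\otimes\Q\ \text{ is spanned by restrictions from $Y_1$ and $Y_2$.}
\end{equation}
This costs nothing. The logarithmic deformations of $X_0$ are unobstructed \cite{KN}, and induce all the deformations of $S$ that preserve those restrictions. So (\ref{G}) holds after a small deformation, which does not change the invariants of $X$.

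Fix a polarisation $H$ on $\X$ and a Chern character $v\in H^{ev}(X,\Q)$ of rank $r>0$. We assume that
\begin{equation} \label{C}
\frac{D.H^2}{r'}\ne\frac{c_1(v).H^2}{r}\qquad\text{for all }D\in H^2(X,\mathbb Z),\ \ 0<r'<r,
\end{equation}
as happens when rank and degree are coprime. The holomorphic Casson invariant $\lambda_v(X)$ is the degree of the virtual cycle on the moduli space of stable sheaves of Chern character $v$.

A \emph{splitting} of $v$ is a pair $v_i\in H^{ev}(Y_i,\Q)$ with a common restriction $w$ to $S$, such that the resulting class on $X_0$ induces $v$ on $X$. Twisting by $\OO(Y_2)$ gives another splitting $(v_1e^S,v_2e^{-S})$, and we always count splittings up to such twists. Call a splitting \emph{regular} if every slope semistable sheaf of class $v_1$ or $v_2$ is slope stable. In that case the moduli spaces $\M_i$ of stable sheaves on $Y_i$ have virtual cycles \cite{Th} of dimension $n$, where
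$$
2n=2-\chi_S(w,w).
$$
Let $\E_i$ be universal sheaves (twisted ones will do), let $p\in S$ be a point, and put $\Theta=-\RHom_S(\E_1|_S,\E_2|_S)$ on $\M_1\times\M_2$.

\begin{Definition} \label{TC}
The Tyurin-Casson invariant of a regular splitting is
$$
\langle v_1,v_2\rangle=\int_{[\M_1]\vir\times[\M_2]\vir}c_{2n}(\Theta)+\frac1r\big(c_1(\E_2|_p)-c_1(\E_1|_p)\big)\,c_{2n-1}(\Theta).
$$
\end{Definition}

The second term makes this independent of the choice of the $\E_i$. Suppose that all the restrictions to $S$ are stable, and that their moduli space $\M_S$ is compact. Markman \cite{Ma} shows that on $\M_S\times\M_S$ the class $c_{2n}(\Theta)$ is the diagonal and $c_{2n-1}(\Theta)$ vanishes. So in that case $\langle v_1,v_2\rangle$ is the intersection number of the two Lagrangians.

To allow for limits that are unstable on $Y_i$ we will define \emph{relative invariants} $J_b$ of a pair $(Y_i,S)$ (Definition \ref{rel}). They count sheaves on $Y_i$ with a chain of $\Pee^1$-bundles over $S$ attached, whose rank may change from one component to the next. At each copy of $S$ such a sheaf has a boundary value, which is the difference of its restrictions from the two sides. The invariant $J_b$ integrates polynomials in the Chern characters of these boundary values. It depends only on $(Y_i,S)$, the class $b$, and stability data.

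\begin{Theorem} \label{main}
For a Tyurin degeneration and a class $v$ satisfying (\ref{G}) and (\ref{C}),
$$
\lambda_v(X)=\sum_\Gamma\Big(\bigotimes_{b\in\Gamma}J_b\Big)(g_\Gamma).
$$
The sum is over finitely many decorated bipartite trees $\Gamma$. Vertices of one kind are copies of $S$. Vertices $b$ of the other kind carry a relative invariant of $(Y_1,S)$ or of $(Y_2,S)$. The trees and the polynomials $g_\Gamma$ in the boundary values are produced from numerical data by the recursion of Theorem \ref{cut}, which has depth at most $r$.

The trees consisting of a sheaf of rank $r$ on $Y_1$ joined to a sheaf of rank $r$ on $Y_2$ belong to splittings of $v$. Those belonging to a regular splitting contribute exactly $\langle v_1,v_2\rangle$.
\end{Theorem}

\begin{Theorem} \label{one}
In rank one there are no other trees, so
$$
\lambda_v(X)=\sum_{(v_1,v_2)}\int_{[\M_1]\vir\times[\M_2]\vir}c_{2n}\big(\!-\RHom_S(\E_1|_S,\E_2|_S)\big).
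$$
Here the $\M_i$ are Hilbert schemes of curves and points on $Y_i$, and the $\E_i$ are universal ideal sheaves twisted by line bundles on $Y_i$.
\end{Theorem}

\begin{Remarks}
In higher rank we obtain the remaining terms recursively, not in closed form. Individually they depend on auxiliary choices of stability, although their sum does not. We expect that they do not cancel in general, but we do not prove this. Nor do we treat rank zero, or classes which violate (\ref{C}).
\end{Remarks}

The mechanism is simple. The sheaves of class $v$ on the fibres of $\X$ form a virtual curve over $C$. Tensoring with $\OO(Y_2)$ does nothing over $t\ne0$ but changes stability over $t=0$. So we can pass from the moduli space to an isomorphic one through a sequence of walls, all supported in the central fibre. There is a determinant line bundle, trivialised over $t\ne0$, which this isomorphism changes by $r$ copies of the central fibre. Its degree therefore changes by $r\lambda_v(X)$, and this must be the sum of the jumps at the walls. A wall where the sheaf breaks into one piece on $Y_1$ and one on $Y_2$ contributes $r\langle v_1,v_2\rangle$.

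At other walls a piece may have positive but unequal ranks on $Y_1$ and $Y_2$. We degenerate the component on which its rank is smaller, creating a new copy of $S$ across which the ranks agree, and cut again there. The smallest rank drops each time, so the process stops.

\section{Virtual moduli cycles on chains}

\subsection*{Expanded degenerations as families of 4-folds}

Fix $m\ge0$ and put $B=C\times_{\Aff^1}\Aff^{m+1}$, where $t=t_0\cdots t_m$. Jun Li's expanded degeneration $Z\to B$ \cite{Li} is a projective small resolution of $\X\times_CB$. Its fibre over the origin is the chain
$$
X[m]=Y^0\cup_{S_0}Y^1\cup_{S_1}\cdots\cup_{S_m}Y^{m+1},
$$
in which $Y^0=Y_1$, $Y^{m+1}=Y_2$, and the other components are $\Pee^1$-bundles over $S$. Each \emph{junction} $S_j$ is a copy of $S$, with normal bundle $N$ on its left and $N^{-1}$ on its right, and is smoothed by $t_j$. The divisor $t_j=0$ has two components $D_j^-$ and $D_j^+$, containing the parts of the chain to the left and right of $S_j$. Put $T_j=\OO(D_j^+)$ and $X[-1]=X$.

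Let $A\cong\Aff^m$ be the quotient of $\Aff^{m+1}$ by the diagonal translations. Then $Z\to A$ is a \emph{smooth} family of quasi-projective Calabi-Yau 4-folds $Z_c$, each fibred over a curve. In $Z_0$ the junctions all lie in one singular fibre, while in a general $Z_c$ they lie in different ones.

We work near the origin of $B$, passing to \'etale neighbourhoods when necessary, and to small balls for topological statements. Cohomology is rational. Our sheaves are compactly supported in some $Z_c$, and the \emph{class} of a sheaf is its Chern character
$$
a\in H^{ev}_c(Z_c)=H_{ev}(X[m]).
$$
By Mayer-Vietoris, $a$ is represented by a tuple $u$ of Chern characters $u_k\in H^{ev}(Y^k)$. The tuple is unique up to \emph{moves}, which transfer a class supported on $S_j$ from one side to the other. The ranks $r_k(a)$ of the $u_k$ are unchanged by moves, and so are the \emph{boundary values}
$$
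w_j(a)=u_j|_{S_j}\,e^N-u_{j+1}|_{S_j}\in H^*(S).
$$

\begin{Lemma} \label{w}
\emph{(i)} The Euler form of $Z_c$ is $\chi(a,b)=\sum_j\chi_S(w_j(a),w_j(b))$.

\emph{(ii)} $aT_j-a$ is the push-forward of $w_j(a)$ from $S_j$. In particular $T_j$ preserves $w_i$ for $i\ne j$.

\emph{(iii)} Smoothing $S_j$ identifies the classes on $X[m]$ having $w_j=0$ with the classes on $X[m-1]$, and preserves the other boundary values.

\emph{(iv)} The algebraic classes are spanned by sheaves which deform to every $Z_c$, and are separated by their pairings with $K(Z)$. A sheaf supported over $t_j\ne0$ has $w_j=0$.
\end{Lemma}

\begin{Proof}
For sheaves on the same component $Y$ we have $\chi(F,G)=\chi_Y(F,G)-\chi_Y(F,G\otimes K_Y)$, and $-K_Y$ is the sum of the junctions in $Y$. For $F$ on $Y^j$ and $G$ on $Y^{j+1}$ we have $\RHom(F,G)=\RHom_S(F|_S\otimes N,G|_S)[-1]$. This gives (i). The bundle $T_j$ is $\OO(S_j)$ on $Y^j$, $\OO(-S_j)$ on $Y^{j+1}$, and trivial on the other components, which gives (ii).

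If $w_j=0$, then $u_j$ and $u_{j+1}e^{S_j}$ glue to a class on $Y^j\cup Y^{j+1}$, which extends to its smoothing. For $m>0$ the inverse in (iii) is pull-back by the contraction of a $\Pee^1$-bundle. For $m=0$ we use the invariant cycle theorem, the monodromy on $H^{ev}(X)$ being trivial.

Pull-backs from $Y_1$ to $D_j^-$, and from $Y_2$ to $D_j^+$, exist in every $Z_c$. By (\ref{G}) and induction along the chain they span the algebraic classes. For fixed $j$ they lie over $t_j=0$, have $w_i=0$ for $i\ne j$, and their values $w_j$ span the algebraic classes on $S$. By (i) they therefore detect $w_j$, which proves the last statement. Finally, a class with all $w_j=0$ comes from $X$, so it is detected by line bundles.
\end{Proof}

A family $\E$ over a scheme $\N$ has Chern character in $H^*(\N)\otimes H_*(X[m])$. Applying $w_j$, extended by zero on odd classes, gives
$$
\omega_j\in H^*(\N)\otimes H^*(S).
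$$
The odd classes lie in $H_3$ and so pair to zero in a 4-fold. Hence for two families Grothendieck-Riemann-Roch gives
\begin{equation} \label{Theta}
\ch\RHom(\E,\E')=\sum_j\int_S\omega_j^\vee\,\omega_j'\,\mathrm{Td}(S).
\end{equation}
A \emph{boundary polynomial} for the class $a$ is a polynomial in the K\"unneth components of the $\omega_j$ that is formally invariant under $\omega\mapsto e^l\omega$. It is thus unaffected by twisting $\E$ by a line bundle from $\N$.

\subsection*{Stability}

A \emph{stability condition} $\zeta=(H,\xi,\eta)$ consists of a polarisation $H$ on $Z$, a class $\xi\in K(Z)_\Q$ of rank one, and a class $\eta\in K(Z)_{\mathbb R}$. The polarisation will always be a power of the original one, twisted by the $T_j$. For a pure 3-dimensional sheaf $F$ of multiplicity $\ell(F)$, the $\zeta$-slope is the pair
$$
\big(\chi(F\otimes\xi\otimes H^k),\ \chi(F\otimes\eta)\big)\big/\ell(F),\qquad k\gg0,
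$$
ordered lexicographically. We think of $\eta$ as a linear function on classes.

The stack $\MM$ of semistable sheaves of class $a$ has a moduli space given by geometric invariant theory. To see this, write a large multiple of $\xi$ as a bundle minus a sum of powers of $H$. Splitting off general sections, it becomes $[V]+p(H)$ for a bundle $V$ and a Laurent polynomial $p$ with $p(1)>0$. Now multiply by $\sum_{|i|\le2}H^{ik}$ with $k\gg0$. This does not affect stability, and makes the second term numerically a positive combination of the $H^{ik}$. So we may take $\xi$ proportional to the class of a bundle, and apply \cite{Si} to modules over its endomorphism algebra. The refinement by $\eta$ is a relative quotient, linearised by determinant line bundles. Only finitely many classes matter, so real parameters can be replaced by rational ones.

Call $\zeta$ \emph{generic} for $a$ if all stable factors of semistable sheaves of class $a$ have classes proportional to $a$. This holds if $\eta$ is \emph{irrational}, meaning that $1$ and its values on a basis of algebraic classes are independent over $\Q$. A generic $\zeta$ can be perturbed to an irrational one without changing $\MM$.

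Call $a$ \emph{anchored} if the set $I(a)=\{j:w_j(a)\ne0\}$ is nonempty. A stable sheaf is simple, so it has connected support in a single fibre of $Z\to B$. By Lemma \ref{w}(iv), that fibre has $t_j=0$ for all $j\in I(a)$. The sheaf therefore lies over the linear subspace
$$
A_a=\{t_i=t_j\ \text{ for all }i,j\in I(a)\}\subset A,\qquad\mathrm{codim}\,A_a=|I(a)|-1.
$$

We will meet only two kinds of stack $\MM$. In the first, all stable factors are anchored. The moduli space is then projective over $A$, since $\{t=0\}\subset B$ is finite over $A$. In the second, $a=v$. A class with $w=0$ comes from $X$, so by (\ref{C}) no proper sum of stable factors has $w=0$. It follows that each sheaf lies over a single point of $B$, and the moduli space is projective over $B$.

To remove automorphisms we add flags. A \emph{framing} is a line bundle $L$ such that $E\otimes L$ is generated by sections and has no higher cohomology, for all the sheaves $E$ under consideration. Given one or more framings, a \emph{flagged sheaf} is a semistable $E$ with a full flag in each $H^0(E\otimes L)$. Give the steps of the flags weights $\theta_i$, strictly decreasing along each flag. A subsheaf $F$ of the same $\zeta$-slope inherits flags, which jump at some set $P(F)$ of steps. We test stability on such $F$ using the slope
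\begin{equation} \label{flagslope}
\frac1{\ell(F)}\sum_{i\in P(F)}\theta_i.
\end{equation}
For generic $\theta$ this gives a fine moduli space $\N$, projective over the moduli space of sheaves. Normalising the universal sheaf by the first line of a flag gives a smooth map $\N\to\MM$. Write $T_{fl}$ for the tangent bundle along the flag varieties. Write $e_a$ for the Euler characteristic of their product, which is the product of the numbers $\chi(a\otimes L)!$.

\subsection*{Orientations}

An orientation at $E$ is a trivialisation of $\det\RHom(E,E)$ whose square is given by Serre duality. A \emph{half} is a perfect complex $\Lambda$ sitting in a self-dual triangle
$$
\Lambda\to\RHom(E,E)\to\Lambda^\vee[-4].
$$
It determines an orientation, which is continuous in families. Exchanging a summand $U$ of $\Lambda$ for its dual changes the orientation by $(-1)^{\chi(U)}$.

We use two constructions. If $F$ is perfect on a Cartier divisor $D\subset Z_c$, the half $\RHom_D(F,F)$ gives an orientation $o_D(F)$. Orientations $o',o''$ at $E',E''$ give an orientation $o'\star o''$ at $E'\oplus E''$, by taking $\RHom(E',E'')$ as half of the cross terms. We transport this to any extension of the two sheaves by degenerating it to the direct sum.

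\begin{Lemma} \label{orient}
The sheaves of class $a$ supported on $X[m]$ have a continuous orientation $o_a$ with the following properties.

\emph{(i)} $o_{a+b}=\epsilon(a,b)\,o_a\star o_b$, where the sign depends only on $a$ and $b$.

\emph{(ii)} If $w_j(a)=0$ then $o_a$ is invariant under $T_j$.

\emph{(iii)} It extends uniquely to each of our stacks $\MM$ near the origin. If $a$ is anchored, $\zeta$ is generic and $w_j(a)=0$, then over $t_j\ne0$ the extension is the orientation for $X[m-1]$, up to one overall sign.

\emph{(iv)} For $m=0$, the orientation $o_v$ is $o_X$ on the smooth fibres. It is $o_{Y_1}\star o_{Y_2}$ on the sum of a sheaf on $Y_1$ and a sheaf on $Y_2$.
\end{Lemma}

\begin{Proof}
Filter $E$ so that each graded piece is a sheaf on one component. Let $E_k$ be the sum of the pieces on $Y^k$, and let $u$ be the tuple of their classes. Transport $o_{Y^0}(E_0)\star\cdots\star o_{Y^{m+1}}(E_{m+1})$ to $E$, and call the result $o_u$. Comparing halves gives
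\begin{equation} \label{beta}
o_{u+u'}=(-1)^{\beta(u',u)}o_u\star o_{u'},\qquad
\beta(u,u')=\sum_k\chi_{Y^k}(u_k,u'_k)+\sum_{k<l}\chi(u_k,u'_l).
\end{equation}

Now move a graded piece $G$, which is a sheaf on $S_j$, from $Y^{j+1}$ to $Y^j$. Let $\mu$ be the change in $u$, and let $E_j,E_{j+1}$ denote the sums of the other pieces. The orientation changes by $-1$ to the power
$$
\chi_{Y^j}(G,E_j)+\chi_{Y^{j+1}}(E_{j+1},G)+\chi_S(G,G\otimes N).
$$
The last term compares $o_{Y^j}(G)$ with $o_{Y^{j+1}}(G)$. It is found by deforming to the normal bundle $N\oplus N^{-1}$, where the two halves become direct summands. By Serre duality and the evenness of $\chi_S$, the whole sum is congruent modulo 2 to
$$
\chi_S(w_j(a),\ch G)=\beta(u,\mu)=-\beta(\mu,u).
$$
Any two tuples representing $a$ differ by a rational combination $\mu$ of moves, so $\beta(u,\mu)$ depends on $u$ only through $a$. Fix one tuple $u^0$ for each class and set
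$$
o_a=(-1)^{\beta(u^0,\,u-u^0)}o_u.
$$
This is unchanged by moves and by refining the filtration. Two filtrations have refinements with the same graded pieces, and the two degenerations fit into one family over $\Aff^2$. So $o_a$ is well defined. In a family over a smooth curve, a filtration of the generic member extends with flat graded pieces, so $o_a$ is continuous. The sign which (\ref{beta}) gives for $o_{a+b}/o_a\star o_b$ is unchanged by moves in either variable, proving (i). Twisting by $T_j$ changes $u$ by a move at $S_j$, proving (ii). If $w(a)=0$ then $o_a=o_u$, which gives the second half of (iv).

Automorphism groups of sheaves are connected, so the orientation double cover descends to the moduli space. This is proper over the base, so a section over the central fibre extends uniquely to a neighbourhood.

To identify the extension, take a curve through the origin of $B$ on which some of the $t_j$ equal a uniformiser and the rest vanish. A component of the generic fibre closes up to a smooth 4-fold $D$, whose central fibre $D_0$ is a subchain. For a bundle $F$ on $D$, the orientation given by the divisor has limit $o_{D_0}(F)$. Cut $D_0$ at a junction $S$ into a left part $D'$ and a right part $D''$. We claim that
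\begin{equation} \label{split}
o_{D_0}(F)=o_{D'}(F')\star o_{D''}(F''),\qquad F'=F|_{D'},\quad F''=F|_{D''}(-S).
\end{equation}
The half $\mathbf R\Gamma(D_0,\mathcal End\,F)$ preserves the subsheaf $F''$, and maps to the sum of the halves for $F'$ and $F''$ with fibre $\mathbf R\Gamma(S,\mathcal End\,F)[-1]$. This fibre maps isomorphically to $\RHom(F',F'')$, as one checks locally with $F=\OO$. So the left hand half degenerates to the right hand one, proving (\ref{split}).

Every flat family of sheaves on the fibres over our curve is built from such bundles by filtrations and finite resolutions. The form $\beta$ is preserved when components are subdivided as in (\ref{split}). So by (\ref{beta}), $o_u$ for the shorter chain specialises to $o_u$ for the longer one. Apply this to a constant family over $t_j\ne0$, which has a semistable limit by Langton's argument (\cite{HL} 2.B.1). This gives (iii).

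For the first half of (iv), choose $m$ so that every connected component of the moduli space of the generic fibre has a point over $\mathbb C((t^{1/(m+1)}))$. Consider the class $v$ on this longer chain. The curve $t_0=\cdots=t_m$ shows that the extended orientation is $o_X$ on every component, and hence over all of the connected set $t\ne0$. The curve $t_0=0$, $t_1=\cdots=t_m$ shows that it is $o_v$ on the copies of $X_0$ there. Near such a copy each $Z_c$ is \'etale over $\X$, so we are done.
\end{Proof}

\subsection*{The relative invariants}

The stack $\MM$ is $(-2)$-shifted symplectic relative to $A$ \cite{Hu}. Over a base we also need its normal cone to be isotropic. By Park (\cite{P2} Theorems B--D), this holds when the period $\int\ch_2(a)\wedge\Omega_c$ of the holomorphic 4-form vanishes for all $c$. (His formula for the period is stated for projective fibres. It is obtained by integrating $\ch_2$ of the universal sheaf over the fibres, and is the same for compact supports.) The period vanishes for a sheaf which deforms to every $Z_c$. By Lemma \ref{w}(iv) it therefore vanishes for all our classes.

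A quasi-projective scheme $\N$, smooth over $\MM$, now has a virtual cycle $[\N]\vir$ of dimension $m+\dim(\N/\MM)-\frac12\chi(a,a)$. See (\cite{BKP} Appendix B) and (\cite{BKLT} Section 2.2). To construct it, pass to an affine bundle over $\N$ with affine total space. There represent $\RHom(\E,\E)[1]$ by a self-dual complex of bundles $V^{-1}\to\cdots\to V^3$. The normal cone gives an isotropic cone in the orthogonal bundle $V^1$, to which we apply the square root Gysin map of \cite{OT}. Replacing $V^0$ by $(V^0\oplus T_{\N/\MM}\oplus T_A)/V^{-1}$ exhibits the result as the cycle of an ordinary 3-term theory. We use three properties of these cycles.
\begin{itemize}
\item They commute with smooth pull-back, with base change in $A$, and with products \cite{P1}.
\item If $\mathbb C^*$ acts on $\N$ over $\MM$, then $[\N]\vir$ is the virtual cycle of the fixed locus divided by the Euler class of half the virtual normal bundle (\cite{OT} Theorem 7.1, \cite{P1} Proposition A.5).
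\item If the obstruction theory is induced by a 2-term perfect obstruction theory which is a half of it, and is oriented by that half, then $[\N]\vir$ is the usual virtual cycle (\cite{P1} Theorem 0.1, for the map to a point).
\end{itemize}

Let $\pi:\N\to A$ be a flagged moduli space with anchored stable factors. For a boundary polynomial $g$ put
\begin{equation} \label{bracket}
\langle g\rangle_a=\frac1{e_a}\,\pi_*\big(g\,e(T_{fl})\cap[\N]\vir\big).
\end{equation}
This lies in the Borel-Moore homology of the image of $\MM$ in a small ball. If $\zeta$ is generic, that image lies in $A_a$. We then define a rational number $J_a(g)$ by
$$
\langle g\rangle_a=J_a(g)\,[A_a].
$$
It depends on $\zeta$ and on the flag data, which we suppress. If all semistable sheaves are stable then $\N$ is a flag bundle, and the flags drop out. By Lemma \ref{w}(i), $J_a$ is nonzero only in complex degree $\sum_{j\in I(a)}\big(1-\frac12\chi_S(w_j,w_j)\big)$. This is the dimension of a Lagrangian in the product of the moduli spaces of the boundary values.

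For $a=v$ and $m=0$ we push forward to $C$ instead, and write $\langle1\rangle_v=J_v(1)[C]$. Over $t\ne0$ the moduli space has a 2-term obstruction theory built from the trace-free part of $\RHom_X(E,E)$ and the tangent line to $C$. That line is dual to $\mathrm{Ext}^3_X(E,E)=\mathbb C$. So the corresponding half differs from $\RHom_X(E,E)$ by a single exchange, and Lemma \ref{orient}(iv) gives
\begin{equation} \label{sign}
J_v(1)=-\lambda_v(X).
\end{equation}

\begin{Definition} \label{rel}
For $Y=Y_1$ or $Y_2$, replace $\X$ by the total space of $K_Y$, and $t$ by the function on it given by the equation of $S$. The chains then have one noncompact end. The \emph{relative invariants} of $(Y,S)$ are the $J_a$ for compactly supported sheaves on these chains.
\end{Definition}

\begin{Lemma} \label{local}
Let $a$ be anchored and $\zeta$ generic.

\emph{(i)} If $w_j(a)=0$ then $J_a$ is, up to sign, the corresponding invariant of $X[m-1]$, with $\omega_j$ set to zero and the stability and flag data restricted.

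\emph{(ii)} If some $r_k(a)=0$ then $J_a$ is a finite signed sum of relative invariants of $(Y_1,S)$, or of $(Y_2,S)$.
\end{Lemma}

\begin{Proof}
By base change, $J_a$ is constant when the geometry varies in a connected family over which the moduli space is proper and the periods vanish. For instance we may multiply the $t_i$ by units before defining $B\to A$, or multiply $\Omega$ by a unit, since we can interpolate linearly.

For (i), choose $i\in I(a)$. Compute the coefficient of $[A_a]$ at the image of a point of $B$ where only $t_j$ is nonzero, after restricting to the hyperplane in $A$ on which $t_j-t_i$ is constant. All the sheaves then lie near that point. There the family is the one for $X[m-1]$, with one coordinate multiplied by a unit. Now use Lemmas \ref{w}(iii) and \ref{orient}(iii).

For (ii), stable sheaves have connected support, so we may suppose by symmetry that $r_{m+1}(a)=0$. Deform $\X$ to the normal bundle $K_{Y_1}$ of $Y_1$, with parameter $s$. Both $t/s$ and $\Omega/s$ extend over $s=0$, where they give the model of Definition \ref{rel}. The expansions and the stability data extend too. The periods vanish for $s\ne0$, and so for all $s$. The sheaves are supported on $\bigcup_jD_j^-$, which is projective over $A$ and independent of $s$. So the moduli spaces are proper over the family, and the orientations $o_u$ are continuous in it. The sum is over the classes on $Y^0\cup\cdots\cup Y^m$ which map to $a$.
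\end{Proof}

\section{The gluing formula}

\subsection*{Simple walls}

Suppose $a=b+c$, and let $g$ be a boundary polynomial for $a$. Define
\begin{equation} \label{delta}
\delta_{b,c}\,g=\mathrm{Res}_{z}\ \sum_{i\ge0}z^{\chi(b,c)-i}\,c_i\big(\RHom(\E_b,\E_c)\big)\ g(\omega^b+e^z\omega^c),
\end{equation}
where $\mathrm{Res}_z$ takes the coefficient of $z^{-1}$. By (\ref{Theta}) this is a polynomial in $\omega^b$ and $\omega^c$. It is invariant under twisting both sheaves, and twisting one of them only translates $z$. So it is a sum of products of boundary polynomials for $b$ and for $c$.

We allow a term $\tau q(F)/\ell(F)$ to be added to (\ref{flagslope}), where $q$ is a rational linear function on classes and $\tau\in\mathbb R$. A wall in the space of $(\tau,\theta)$ determines a partition of the steps of the flags into two sets $P$ and $P^c$. A generic path meets the walls one at a time. So does a line on which only $\tau$ varies, if $\theta$ is generic.

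\begin{Lemma} \label{wall}
On crossing such a wall, $\langle g\rangle_a$ increases by
$$
\sum_{b+c=a}\epsilon(b,c)\,\frac{e_be_c}{e_a}\ \big(\langle\ \rangle_b\cdot\langle\ \rangle_c\big)(\delta_{b,c}\,g).
$$
The sum is over the classes of flagged sheaves with steps $P$ and $P^c$ whose slopes agree on the wall, and $b$ is the one whose slope overtakes the other. The pieces carry the inherited stability, and the dot is the intersection product in $A$.

The same holds with an extra insertion $x$, the first Chern class of a line bundle on the rigidified stack which is trivialised where the sheaf does not meet $t_j=0$. The equality is then one of classes supported on the image of the locus where it does.
\end{Lemma}

\begin{Proof}
A strictly polystable flagged sheaf has exactly two summands, since a third would put us on a second wall. Let $\mathcal L$ be the ratio of the tautological lines at one step in $P$ and one in $P^c$. It has weight $\pm1$ under the stabiliser $\mathbb C^*$ of such an object. The master space \cite{Tha}, which is the stable part of $\Pee(\OO\oplus\mathcal L)$, is therefore a scheme. It is smooth over $\MM$ and projective over the moduli space of sheaves. Its $\mathbb C^*$-fixed loci are the moduli spaces on the two sides of the wall, as divisors with normal weights $\pm1$, and the spaces $\N_b\times_A\N_c$.

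Along the last of these, the fixed part of the obstruction theory is that of the product over $A$. Half of the moving part is the sum of $\RHom(\E_b,\E_c)[1]$, of weight $z$, and the moving part of $T_{fl}$. With this half the orientation on the fixed locus is $\epsilon(b,c)$ times the product orientation. The moving part of $T_{fl}$ cancels against the insertion $e(T_{fl})$, leaving the insertions for $b$ and $c$. Now localise, push forward and take the residue in $z$. The master space itself contributes a polynomial in $z$, which has no residue. The class $x$ lifts to equivariant cohomology with supports, so it may be inserted throughout.
\end{Proof}

The class $x$ that we need is as follows. Fix $j$ with $w_j(a)=0$, and write $T=T_j$ and $h=1-H^{-1}\in K(Z)$. Put
$$
\gamma=[\OO_{D_j^-}]\,h^2/(H^2.S_j),\qquad x=c_1\big(\mathbf R\Gamma(\E\otimes\gamma)\big).
$$
This is supported where the sheaf meets $t_j=0$. The class $[\OO_{D_j^-}]$ restricts to $1-\OO(S_j)$ on $Y^j$, to $1-\OO(-S_j)$ on $Y^{j+1}$, and to zero on the other components. So on forgetting its support, $x$ is the boundary polynomial
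\begin{equation} \label{x}
x=-(\omega_j|_p)_1,
\end{equation}
minus the first Chern class of the boundary value at a point $p\in S$.

\begin{Lemma} \label{framing}
Let $a$ be anchored, $w_j(a)=0$ and $\zeta$ generic. Then $\langle g\rangle_a$ and $\langle xg\rangle_a$ depend on the framings only through the numbers $\chi(a\otimes L)$.
\end{Lemma}

\begin{Proof}
We compare framings by using several at once, as in \cite{Jo}, and induct on $\ell(a)$. Add one more framing $L_0$ with very small generic weights. This replaces $\N$ by a flag bundle over it, and so changes nothing. Now move along a generic path until the weights of $L_0$ dominate. The moduli space is then a flag bundle over the one defined by $L_0$ alone, so the answer does not involve the other framings.

Only classes proportional to $a$ occur on the way. So the walls and their coefficients depend only on the weights and the numbers $\chi(a\otimes L)$. These classes have $w_j=0$, so $x=x_b+x_c$ on the fixed loci, with supports. By Lemma \ref{wall} and induction, the jumps also depend only on these data.
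\end{Proof}

\subsection*{Cutting at a junction}

Now suppose that $w_j(a)=0$ and $w_i(a)\ne0$ for all $i\ne j$. If $m=0$ we take $a=v$. Let $\zeta=(H,\xi,\eta)$ with $\eta$ irrational. Since $aT=a$, tensoring with $T$ identifies the semistable sheaves for $\zeta T=(H,\xi T,\eta T)$ with those for $\zeta$.

\begin{Lemma} \label{path}
We can pass from $\zeta$ to $\zeta T$ in finitely many steps of two kinds. The first kind does not change the semistable sheaves of class $a$ or their stable factors. The second moves $\eta$ along a segment to $\eta+q$, where $q$ is a rational linear function of $w_j$.

At each point of such a segment, the classes of the stable factors span a space of dimension at most two. Those with $q=0$ are proportional to $a$. A semistable sheaf with a factor not proportional to $a$ lies over the origin of $B$.
\end{Lemma}

\begin{Proof}
Order $\Q[h]/h^3$ lexicographically, with $h$ infinitesimal. Consider $\xi_\sigma=\xi\big(1+\sigma(T-1)\big)$ for $0\le\sigma\le1$ in this ring. The twisted slopes differ from the ordinary slope by a bounded amount. So the sheaves of class $a$ that can be semistable form a bounded family. By Grothendieck's lemma (\cite{HL} 1.7.9), their possibly destabilising saturated subsheaves have finitely many classes $b$.

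The twisted Hilbert polynomial of $b-\frac{\ell(b)}{\ell(a)}a$ has the form $p_b+\sigma q_b$. Here $h$ acts as a difference operator, and
$$
q_b(k)=\chi\big((bT-b)\otimes\xi\otimes H^k\big)
$$
has degree $d\le2$ and is linear in $w_j(b)$. If $q_b=0$ or $\deg p_b>d$, the sign of $p_b+\sigma q_b$ is constant. Otherwise it is monotone in $\sigma$, and is zero on exactly one coset of $(h^{d+1})$.

The ends of these cosets cut $[0,1]$ into finitely many intervals, on each of which nothing changes. Distinct cosets have no end in common, so passing from one interval to the next means entering or leaving a single coset. The ties which hold inside it are broken outside it by the coefficient of $k^d$ in $q_b$, or by its negative. So we first add to $\eta$ a large multiple of that function, and can then pass to the next interval without changing any inequality. On reaching $\sigma=1$, note that $\eta T-\eta$ is a function of $w_j$. So one more rational segment takes us close enough to $\eta T$ to give the same inequalities.

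At a point of a segment, $\eta$ has been changed by a rational function plus a real multiple of $q$. Since $\eta$ is irrational, a factor with $q(b)=0$ is proportional to $a$. Likewise $q(b')b-q(b)b'$ is proportional to $a$ for any two factors $b,b'$. This gives the dimension bound.

If a sheaf has a factor not proportional to $a$, then it has two on which $q$ takes opposite signs. Both have $w_j\ne0$, and $a$ is in their span. So for each $i\ne j$ one of them has $w_i\ne0$, and lies over $t_i=t_j=0$. This forces $c=0$. All the factors are anchored, so they lie over the origin.
\end{Proof}

Each segment thus meets finitely many points $\eta_0$ at which stability is not generic. Fix a framing $L$ and generic weights $\theta$. To cross $\eta_0$ we use flagged $\eta_0$-semistable sheaves, and let $\tau$ run from $-\infty$ to $+\infty$. The two ends give the flagged moduli spaces just before and just after $\eta_0$.

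A \emph{decomposition} of $a$ is the result of the following choices. Choose one of the simple walls met in this way, and a pair $(b,c)$ on it. For each of the two pieces, either stop, or choose a simple wall which that piece meets as $\tau$ continues to $+\infty$ and split it there. Continue until all pieces have stopped.

This gives classes $b_1,\ldots,b_k$ with sum $a$. Each is given its inherited weights and the stability condition just after $\eta_0$, which is generic for it by Lemma \ref{path}. Let $\epsilon$ be the product of the signs $\epsilon(b,c)$ that were used, and $\delta$ the composite of the operators (\ref{delta}). The \emph{graph} of the decomposition joins $b_i$ to the junctions in $I(b_i)$.

\begin{Theorem} \label{cut}
Suppose that $\rho=r_j(a)=r_{j+1}(a)$ is positive. For any boundary polynomial $f$ not involving $\omega_j$,
$$
J_a(f)=-\frac1\rho\sum\epsilon\ \frac{e_{b_1}\cdots e_{b_k}}{e_a}\ \big(J_{b_1}\otimes\cdots\otimes J_{b_k}\big)\big(\delta(xf)\big).
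$$
The sum is over the decompositions whose graph is a tree. Only finitely many terms are nonzero. In each of them, every $b_i$ is anchored and has rank less than $\rho$ on $Y^j$ or on $Y^{j+1}$.
\end{Theorem}

\begin{Proof}
We follow $\langle xf\rangle_a$ from $\zeta$ to $\zeta T$. A sheaf whose factors are proportional to $a$ has $t_i=0$ for all $i\ne j$. Together with Lemma \ref{path}, this shows that the support of $x$ always lies over the origin. It is therefore compact, and $\langle xf\rangle_a$ is a number.

First compare the two ends. Tensoring with $T$ identifies the final moduli space with the initial one for the framing $L\otimes T^{-1}$. It preserves the orientation by Lemma \ref{orient}(ii), and preserves $f$ by Lemma \ref{w}(ii). In $x$ it replaces $\gamma$ by $\gamma T^{-1}$, and
$$
\gamma-\gamma T^{-1}=[\OO_{D_j^-\cap D_j^+}]\,h^2/(H^2.S_j).
$$
As $D_j^-\cap D_j^+=S\times A$, this is an average of structure sheaves of sections $\{p\}\times A$. Near such a section, the divisor of the torsion sheaf $\E$ is $\rho$ times the fibre on which it lies. That fibre meets the section along $t_j=0$. So $x$ is replaced by $x-\rho\,[t_j=0]$, as a class with supports.

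The change of framing has no effect. This is Lemma \ref{framing}, since $aT=a$. (For $a=v$ the sheaves are stable and the flags drop out.) Finally $t_j$ is a coordinate on the line $A_a$, or on $C$ if $a=v$. So the total change in $\langle xf\rangle_a$ is $-\rho J_a(f)$.

On the other hand, the total change is the sum of the jumps in Lemma \ref{wall}. By Lemma \ref{path} each $\N_b\times_A\N_c$ lies over the origin, so we may now forget the support of $x$ and use (\ref{x}). Apply Lemma \ref{wall} to each piece, to write its invariant as its value at $\tau=+\infty$ minus the later jumps. Repeat until every piece has been moved to $\tau=+\infty$, which happens because multiplicities decrease. We absorb the minus sign of each later jump into $\epsilon$.

This gives the stated sum over all decompositions, with each term multiplied by the intersection product $[A_{b_1}]\cdots[A_{b_k}]$. The $b_i$ are anchored, since each has $q\ne0$ or is proportional to $a$. (For $a=v$ the second case is excluded by (\ref{C}).) The subspaces $A_{b_i}$ meet only at the origin, which says that the graph is connected. Their product is $1$ if
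$$
\sum_i\big(|I(b_i)|-1\big)=m,
$$
and is zero otherwise. The graph has $k+m+1$ vertices and $\sum|I(b_i)|$ edges, so this is the condition that it be a tree. Finiteness follows from boundedness.

At least two of the $b_i$ have $w_j\ne0$, and each of these has positive rank on $Y^j$ or $Y^{j+1}$. So no $b_i$ can have the full rank $\rho$ on both.
\end{Proof}

Thus, explicitly, the sign $\epsilon$ in Theorem \ref{cut} is $(-1)^{k-2}$ times the product of the $\epsilon(b,c)$.

\medskip
\begin{Proof}\emph{of Theorems \ref{main} and \ref{one}\ \ }
Apply Theorem \ref{cut} with $m=0$, $a=v$ and $f=1$. By (\ref{sign}) this expresses $\lambda_v(X)$ in terms of invariants $J_b$ of anchored classes with $\min_kr_k(b)<r$.

Take one such $b$, and use Lemma \ref{local}(i) to smooth every junction where its boundary value vanishes. If its minimal rank is zero then Lemma \ref{local}(ii) turns $J_b$ into relative invariants.

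Otherwise choose a component on which the rank is minimal, and degenerate it by adding a $\Pee^1$-bundle. This creates a new junction $S_j$ with $w_j(b)=0$. Pull back the stability data, and perturb $\eta$ to be irrational. For the polarisation take a large power of the pull-back of $H$, twisted by whichever of $T_j^{\pm1}$ is positive on the new rulings. By Lemma \ref{local}(i) again, $J_b$ changes at most by a sign. Theorem \ref{cut} now applies, and expresses it in terms of classes of smaller minimal rank.

After at most $r$ rounds only relative invariants remain. The classes and stability conditions which can occur form a finite set that does not depend on the flags. So we may take the first framing to be a power of $H$ so large and divisible that it extends to a framing at every later stage. Each round replaces a vertex $b$ by a tree joining the junctions in $I(b)$ and one new one. The final graphs are therefore trees.

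It remains to find the contribution of a regular splitting. Let $b$ be the class of a sheaf $E_1$ on $Y_1$ with Chern character $v_1$. Let $c$ be the class of $E_2(-S)$, where $E_2$ is a sheaf on $Y_2$ with Chern character $v_2$. Then $b+c=v$.

A semistable sheaf $E$ supported on $Y_i$ is scheme-theoretically supported there, because the map $E(-Y_i)\to E$ decreases slope and so vanishes. Likewise $\mathrm{Ext}^3_{Y_i}(E,E)=0$. So for any stability data the flagged moduli spaces are flag bundles over the $\M_i$, and $o_{Y_i}$ gives the virtual cycles of \cite{Th}. By Lemma \ref{orient}(iv) there is no further sign.

We have $\RHom(\E_b,\E_c)=\Theta$ in $K$-theory, of rank $2n-2$. By (\ref{x}),
$$
x(\omega^b+e^z\omega^c)=rz+c_1(\E_2|_p)-c_1(\E_1|_p).
$$
So $\frac1r\delta_{b,c}\,x$ is the integrand of Definition \ref{TC}. Whenever the $\zeta$-slope of $b$ passes that of $c$, we cross one simple wall for each of the $e_v/e_be_c$ possible sets $P$. Together these contribute $\langle v_1,v_2\rangle$, or its negative if the slopes cross in the other direction.

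Let $s(b)$ be $1$ if $b$ has larger slope than $v$ at the start of the path, and $0$ otherwise. The net number of crossings for $b$ is $s(bT)-s(b)$. Twisting by $T$ raises the slope of a sheaf on $Y_1$ by a fixed positive amount. So the sum of these numbers over all twists $bT^k$ of the splitting telescopes to $1$. This proves Theorem \ref{main}.

If $r=1$ the only possible pieces have ranks $(1,0)$ and $(0,1)$, and every splitting is regular. For twisted universal ideal sheaves $c_1(\E_i|_p)=0$, and Theorem \ref{one} follows.
\end{Proof}

\subsubsection*{Examples}

\noindent $\ \bullet\ \,$ For ideal sheaves of points we have $w=1$ and $n=0$. So Theorem \ref{one} says that the generating series for $X$ is the product of those for $Y_1$ and $Y_2$. For any projective 3-fold this series is the MacMahon function $M(-q)$ raised to the power $\int c_3-c_1c_2$ \cite{LP}. Here $\int_{Y_i}c_1c_2=24$, so the formula reduces to the identity
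$$
e(X)=e(Y_1)+e(Y_2)-2e(S).
$$

\noindent $\ \bullet\ \,$ Degenerate a general quintic to a hyperplane $Y_1=\Pee^3$ and a quartic. To make the total space smooth, take $Y_2$ to be the blow-up of the quartic along the curve $\Sigma\subset S$ cut out by the quintic. This curve has degree $20$ and genus $51$. The ideal sheaves of lines have two splittings with nonempty moduli spaces.

In the first there is no curve in $Y_1$, and $n=0$. We count lines in the quartic which meet $\Sigma$. The lines sweep out a surface of degree $320$, so this gives $5\cdot320=1600$.

In the second there is a line in $Y_1$, matched by four exceptional fibres in $Y_2$. The Lagrangians are the Grassmannian of lines and $\mathrm{Sym}^4\Sigma$, inside $\mathrm{Hilb}^4S$. Their intersection number counts quadrisecants to $\Sigma$. By Cayley's formula it is
$$
\frac{18\cdot17^2\cdot16}{12}-\frac{51\cdot222}2=1275.
$$
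We recover Katz's decomposition $2875=1600+1275$ \cite{Ka}. \medskip

\noindent $\ \bullet\ \,$ In Casson's own case of rank two, with odd degree, the trees can be listed. The first cut gives pieces of ranks $(2,0)$, $(0,2)$, $(1,0)$, $(0,1)$, $(1,2)$ and $(2,1)$. The first four live on one side already. They give the Tyurin-Casson terms, together with terms in which the sheaf on one or both sides has split into two of rank one.

A piece of ranks $(1,2)$ is paired with a rank one sheaf on $Y_1$, and has to be cut once more. It becomes $(1,1,2)$ on $X[1]$. By Lemma \ref{path} this can only break as $(1,0,0)+(0,1,2)$. So the resulting tree has two Hilbert schemes of $Y_1$ at its ends and one relative invariant of $(Y_2,S)$ in the middle. This is the shape one would expect from bundles whose limit splits on $Y_1$ but not on $Y_2$. The pieces of ranks $(2,1)$ give the mirror image.

\end{document}
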